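\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\title[K-unstable Fano manifolds with large alpha invariants]{K-unstable Fano manifolds with alpha invariants close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{C}^{\times}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sU}{\mathcal{U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
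\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
By a theorem of Fujita, a Fano manifold of dimension $n\geq 2$ with alpha invariant at least $n/(n+1)$ is K-stable. We prove that this bound is asymptotically optimal: in every large dimension $n$ there is a K-unstable smooth Fano variety $X$ with $\alpha(X)>1-11/\sqrt{\log n}$. In particular, no lower bound on $\alpha(X)$ by a constant less than one guarantees a K\"ahler-Einstein metric.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a Fano manifold of dimension $n$. Tian \cite{Tia87} proved that $X$ carries a K\"ahler-Einstein metric once its alpha invariant exceeds $n/(n+1)$. This article is about the best constant in that criterion. We use the algebraic form of the invariant, due to Demailly.

\begin{definition}[{\cite{Tia87}, \cite[Appendix A]{CS08}}]
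Let $W$ be a projective klt variety and $L$ an ample $\Q$-divisor on $W$. We write $\alpha(W,L)$ for the supremum of the numbers $c$ such that $(W,cD)$ is log canonical for all effective $D\sim_\Q L$. If $-K_W$ is ample, we put $\alpha(W):=\alpha(W,-K_W)$.
\end{definition}

Odaka and Sano \cite{OS12} showed that a klt Fano variety with $\alpha>n/(n+1)$ is K-stable. For singular varieties this is sharp. Liu and Zhuang \cite{LZ22} found examples with $\alpha=n/(n+1)$ that are not K-stable, and K-unstable examples with $\alpha=(n-1)/n$. Liu and Wu \cite{LW26} found K-unstable examples between these two values. Wu and Zeng \cite{WZ26} then realized every rational number in $(0,n/(n+1))$ for $n\geq 3$.

Manifolds behave better. Fujita \cite[Theorem 1.2]{Fuj19a} proved that a Fano manifold with $n\geq 2$ and $\alpha\geq n/(n+1)$ is K-stable. To measure how far his hypothesis can be weakened, set
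\[
a_n:=\sup\{\alpha(X)\mid X\text{ is a smooth Fano $n$-fold that is not K-stable}\}.
\]
The example $(\pr^1)^n$ gives $a_n\geq 1/2$, and $a_2=1/2$ by \cite{Che08}. Moreover, $\alpha(X)>1/2$ forces the automorphism group to be finite \cite[Theorem 1.5]{LZ22}. The strongest conceivable form of Fujita's theorem is thus $a_n=1/2$, and we know of no example in the literature that contradicts it. We show that it is false, as is the same statement with any other constant less than one.

\begin{theorem}[Main Theorem]\label{mainthm}
Let $d\geq 3$ and $n\geq\exp(66d^2)$ be integers. Then there is an $n$-dimensional Fano manifold $X$ which is not K-semistable and satisfies
\[
\alpha(X)>1-\frac1d.
\]
\end{theorem}

These manifolds have finite automorphism groups by \cite{LZ22}, and no K\"ahler-Einstein metrics by \cite{Ber16}. Taking $d=\lfloor\sqrt{(\log n)/66}\rfloor$, we obtain the following.

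\begin{corollary}\label{maincor}
For $n\geq\exp(594)$ we have
\[
1-\frac{11}{\sqrt{\log n}}<a_n\leq\frac{n}{n+1}.
\]
In particular, $\lim_{n\to\infty}a_n=1$.
\end{corollary}

\begin{remark}
The new part of Corollary \ref{maincor} is the lower bound; the upper bound is the known one. We do not determine $a_n$ for a fixed $n\geq 3$, and we do not know whether $1-a_n$ decays like a power of $n$. The numerical constants have not been optimized.
\end{remark}

The proof uses the valuative criterion \cite{Fuj19b, Li17}, recalled in \S\ref{K_section}. We need a subvariety along which anticanonical sections vanish, on average, to an order greater than its codimension. We start from a polarized flag bundle with $\alpha\geq 1$ and a subvariety of codimension $r$ whose average vanishing order is almost $r-1$ (\S\ref{flag_section}). To the $m$-th member of the flag we attach a family of complete intersections of $m$ forms of degree $d$. This raises the average by about $1/(d^2m)$, while all these families together lower $\alpha$ only by the factor $d/(d+1)$ (\S\ref{fib_section}). Since the harmonic series diverges, the average exceeds $r$ when the flag is long enough (\S\ref{proof_section}). A last fibration in hypersurfaces makes the polarization anticanonical.

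We work over $\C$ and follow \cite{KM98} for singularities of pairs. Log discrepancies are denoted by $A_W(\cdot)$. Pullbacks of divisor classes are usually omitted from the notation.

\section{K-stability}\label{K_section}

We need only one necessary condition for K-semistability.

\begin{definition}[{see \cite[\S 3]{BJ20}}]
Let $W$ be a smooth projective variety and $Z\subsetneq W$ an irreducible subvariety. Let $\ord_Z$ be the order of vanishing at the generic point of $Z$. It is the valuation of a prime divisor $E$ over $W$ with $A_W(E)=\codim Z$. For a divisor $L$ on $W$, put
\[
w_Z(L):=\sum_{j\geq 1}\dim\{\sigma\in H^0(W,L)\mid\ord_Z\sigma\geq j\}.
\]
This is the maximum of $\sum_i\ord_Z\sigma_i$ over all bases $(\sigma_i)$ of $H^0(W,L)$. For ample $L$, put
\[
S(L;Z):=\lim_{k\to\infty}\frac{w_Z(kL)}{k\,h^0(W,kL)}
=\frac{1}{\vol(L)}\int_0^\infty\vol(L-xE)\,dx.
\]
\end{definition}

\begin{theorem}[{\cite{Fuj19b, Li17}}]\label{val_theorem}
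If a Fano manifold $X$ is K-semistable, then $S(-K_X;Z)\leq\codim Z$ for every irreducible subvariety $Z\subsetneq X$.
\end{theorem}

We will estimate $S$ by the weights of a degeneration, using the following standard construction. For a projective scheme $W$ with a $\Gm$-action, let $W^\sharp\to\pr^1$ be the bundle with fiber $W$ associated with $\A^2\setminus\{0\}\to\pr^1$. A linearized vector bundle on $W$ induces a vector bundle on $W^\sharp$, denoted by the same letter. We fix the sign so that a section of weight $j$ gives a summand $\sO_{\pr^1}(j)$ of the direct image. If $L$ is ample and linearized, asymptotic Riemann-Roch gives
\begin{equation}\label{weight_eq}
\lim_{k\to\infty}\frac{\text{sum of the weights on }H^0(W,kL)}{k\,h^0(W,kL)}
=\frac{\int_{W^\sharp}\exp L}{\int_W\exp L}.
\end{equation}
We have $(W_1\times W_2)^\sharp=W_1^\sharp\times_{\pr^1}W_2^\sharp$. Hence, for polynomials $\theta_i$ in the Chern classes of linearized bundles on $W_i$,
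\begin{equation}\label{leibniz_eq}
\int_{(W_1\times W_2)^\sharp}\theta_1\theta_2
=\int_{W_1^\sharp}\theta_1\int_{W_2}\theta_2+\int_{W_1}\theta_1\int_{W_2^\sharp}\theta_2.
\end{equation}

\section{Fibrations in complete intersections}\label{fib_section}

In this section we bound the alpha invariant of a fibration in terms of its base. The letter $\zeta$ denotes the hyperplane class of a projective space. It follows from the definition that, for ample $L$ and $L'$,
\begin{equation}\label{mono_eq}
\alpha(W,L')\geq\alpha(W,L)/\lambda\quad\text{if $\lambda L-L'$ is $\Q$-effective.}
\end{equation}

The base change and the use of inversion of adjunction in the next proof follow Pukhlikov \cite[\S 1]{Puk15}.

\begin{lemma}\label{fib_lemma}
Let $B$ be a smooth projective variety, $L$ an ample $\Q$-divisor on $B$, and $\sG$ a globally generated vector bundle of rank $m<b$ on $B$. Let $W\subset B\times\pr^b$ be the zero scheme of a section of $\sG\boxtimes\sO(d)$. Assume that $W$ is smooth and that every fiber $W_p\subset\pr^b$ is a klt variety of codimension $m$ with $\alpha(W_p,\zeta)\geq 1$. Then
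\[
\alpha(W,L+\zeta)\geq\min\left\{1,\ \alpha\left(B,L+\tfrac1d c_1(\sG)\right)\right\}.
\]
\end{lemma}

\begin{proof}
Fix a positive rational number $c$ smaller than the right-hand side, an effective $D\sim_\Q L+\zeta$, and a divisorial valuation $v$ over $W$. We prove that $A_W(v)\geq c\,v(D)$.

The pair $(W_p,cD|_{W_p})$ is klt for general $p$, so $(W,cD)$ is klt over the generic point of $B$. We may therefore assume that $v$ is nontrivial on $\C(B)$. Then $v|_{\C(B)}=a\ord_E$, where $a>0$ and $E$ is a prime divisor on a smooth projective birational model $B'\to B$ \cite[Lemma 4.1]{BHJ17}.

Let $f\colon W':=W\times_BB'\to B'$ be the projection. It is flat, and its fibers are normal irreducible complete intersections. Thus $W'$ is a normal Gorenstein variety, $K_{W'/W}=f^*K_{B'/B}$, and $E':=f^*E$ is a prime divisor. Write the pullback of $D$ as $xE'+D'$, where $D'$ is effective and does not contain $E'$.

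For general $p\in E$, the restriction $D'|_{W_p}\sim_\Q\zeta$ is defined and $(W_p,cD'|_{W_p})$ is klt. The fiber $W_p$ is cut out by local coordinates of $B'$ at $p$, one of which defines $E$. Repeated inversion of adjunction \cite[Theorem 5.50]{KM98} shows that $(W',E'+cD')$ is plt near $W_p$. The center of $v$ on $W'$ dominates $E$, so it meets $W_p$. Hence $A_{W'}(v)\geq a+c\,v(D')$, and
\[
A_W(v)=A_{W'}(v)+a(A_B(E)-1)\geq aA_B(E)+c\,v(D').
\]

Since $v(D)=ax+v(D')$, it remains to show that $A_B(E)\geq cx$. The class of $W'$ in $B'\times\pr^b$ is $\sum_ic_i(\sG)(d\zeta)^{m-i}$. Therefore
\[
f_*(D'\cdot\zeta^{b-m})\sim_\Q d^m\left(L+\tfrac1dc_1(\sG)-xE\right).
\]
The left-hand side is effective because $\zeta$ is base point free. So some effective $\Q$-divisor in the class $L+\frac1dc_1(\sG)$ has order at least $x$ along $E$. The choice of $c$ gives $A_B(E)\geq cx$.
\end{proof}

To control the fibers we use two known results.

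\begin{theorem}\label{known_theorem}
\begin{enumerate}
\item\label{known1}
{\rm(Pukhlikov, Cheltsov; see \cite[Proposition 2.1]{Suz17})} Let $W$ be a smooth complete intersection of codimension $m$ in a projective space, and let $D\sim_\Q\zeta$ be effective. Then the set of points where $D$ has multiplicity greater than $1$ has dimension less than $m$.
\item\label{known2}
{\rm(\cite[Theorem 4]{Puk15})} Let $M\geq 10$. Outside a closed subset of $|\sO_{\pr^M}(M)|$ of codimension at least $(M-7)(M-6)/2-5$, every hypersurface is a terminal Fano variety with $\alpha\geq 1$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{ci_lemma}
Let $d\geq 3$, $m\geq 1$ and $b:=(d+3)m-1$. Let $\Lambda\subset H^0(\pr^b,\sO(d))$ be a general subspace with
\[
\dim\Lambda\leq\binom{m+3}{3}-(m+1)b.
\]
\begin{enumerate}
\item\label{ci1}
Any $j\leq m+1$ linearly independent members of $\Lambda$ define a subscheme of pure codimension $j$.
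\item\label{ci2}
For $j=m$, this subscheme $W$ is a klt variety with $\alpha(W,\zeta)\geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a form $g$ is singular along an $m$-dimensional variety $\Sigma$. Let $\Pi$ be the tangent $m$-plane of $\Sigma$ at a smooth point $p$. Near $p$ we have $g\in I_\Sigma^2$, so $g|_\Pi$ vanishes to order at least $4$ at $p$. For fixed $(p,\Pi)$ this imposes $\binom{m+3}{3}$ independent conditions on $g$, as $d\geq 3$. The pairs $(p,\Pi)$ depend on at most $(m+1)b$ parameters. Hence every nonzero member of $\Lambda$ has singular locus of dimension at most $m-1$.

Now take $j\leq m+1$ independent members. A common zero at which their Jacobian has rank less than $j$ is a singular point of a nonzero linear combination. Such points form a set of dimension at most $m+j-2<b-j$. This proves \eqref{ci1}. For $j=m$ it also shows that $\dim\operatorname{Sing}W\leq 2m-2$. Thus $W$ is normal, and it is irreducible because it is connected.

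Let $D\sim_\Q\zeta$ be effective on $W$, and let $c\in(0,1)$ be rational. The intersection of $W$ with $2m-1$ general hyperplanes is smooth. Applying Theorem \ref{known_theorem} \eqref{known1} to it, we see that the non-klt locus of $(W,cD)$ has dimension at most $3m-2$.

Suppose that this locus is nonempty, of dimension $i$. Cut $W$ by $i$ general hyperplanes to get $W'$. The multiplier ideal $\sJ$ of $(W',cD|_{W'})$ defines a nonempty finite scheme. We have $-K_{W'}=(3m-i)\zeta$, so $-\zeta-(K_{W'}+cD|_{W'})$ is ample. By Nadel vanishing \cite[\S 9.4]{Laz04}, $H^1(W',\sJ(-\zeta))=0$. Then $H^0(W',-\zeta)=0$ surjects onto $H^0(\sO_{W'}/\sJ)\neq 0$, which is absurd. Thus $(W,cD)$ is klt, and \eqref{ci2} follows.
\end{proof}

The next proposition turns a polarized manifold into a Fano manifold, with little loss in $\alpha$ and $S$.

\begin{proposition}\label{fano_proposition}
Let $Y$ be a smooth projective variety of dimension $n_0$ and $L$ an ample divisor on $Y$. Assume that $\Gamma:=-K_Y-L$ and $NL-\Gamma$ are base point free for some positive integer $N$. Let $M\geq 10$ satisfy $(M-7)(M-6)/2-5>n_0$, and let $X\subset Y\times\pr^M$ be a general member of $|\Gamma+M\zeta|$. Then the following hold.
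\begin{enumerate}
\item\label{fano1}
$X$ is a Fano manifold of dimension $n_0+M-1$, and
\[
\alpha(X)\geq\min\left\{1,\ \frac{\alpha(Y,L)}{1+N/M}\right\}.
\]
\item\label{fano2}
The preimage $Z_X\subset X$ of an irreducible subvariety $Z\subsetneq Y$ is irreducible of the same codimension, and
\[
S(-K_X;Z_X)\geq\frac{S(L;Z)}{1+n_0N/M^2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Bertini's theorem $X$ is smooth, and by adjunction $-K_X=L+\zeta$. For each $p\in Y$, the restriction map $H^0(\Gamma+M\zeta)\to H^0(\{p\}\times\pr^M,\sO(M))$ is surjective. By Theorem \ref{known_theorem} \eqref{known2} and a dimension count, every fiber of $X\to Y$ is a terminal hypersurface with $\alpha\geq 1$. Now \eqref{fano1} follows from Lemma \ref{fib_lemma} and \eqref{mono_eq}.

The morphism $X\to Y$ is flat with irreducible fibers, which gives the first claim of \eqref{fano2}. Let $\varphi$ be the equation of $X$. For $k\gg 0$,
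\[
H^0(X,-kK_X)=\frac{H^0(Y,kL)\otimes H^0(\sO(k))}{\varphi\cdot\bigl(H^0(Y,kL-\Gamma)\otimes H^0(\sO(k-M))\bigr)}.
\]
Filter the numerator by the order along $Z\times\pr^M$. This order is a lower bound for the order of the restriction along $Z_X$, and $\varphi$ has order zero. Since $\Gamma$ is effective, we obtain
\begin{align*}
w_{Z_X}(-kK_X)&\geq w_Z(kL)\binom{k+M}{M}-w_Z(kL-\Gamma)\binom{k}{M}\\
&\geq w_Z(kL)\left(\frac{M}{(M-1)!}k^{M-1}+O(k^{M-2})\right).
\end{align*}
On the other hand, with $n=n_0+M-1$,
\[
\frac{((-K_X)^n)}{n!}=\frac{M}{(M-1)!}\cdot\frac{(L^{n_0})}{n_0!}
\left(1+\frac{n_0(\Gamma\cdot L^{n_0-1})}{M^2(L^{n_0})}\right).
\]
The inequality $(\Gamma\cdot L^{n_0-1})\leq N(L^{n_0})$ completes the proof.
\end{proof}

\section{A flag bundle}\label{flag_section}

In this section we study the base of our construction. Fix integers $N>r\geq 2$ and a vector space $V$ of dimension $N$, and put $V^+:=V\oplus\C e$. Let $G$ be the Grassmannian of $r$-dimensional subspaces of $V$, with tautological subbundle $\sU$. Put $\sE:=\sU\oplus\sO_Ge$. Let $\pi\colon P\to G$ be the bundle of flags
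\[
\sF_1\subset\sF_2\subset\cdots\subset\sF_{r-1}\subset\sE,\qquad\operatorname{rank}\sF_m=m.
\]
Note that the last inclusion has corank two. The classes $\omega_m:=c_1(\sF_m^*)$ and $H:=c_1(\sU^*)$ are base point free and form a basis of $\operatorname{Pic}P$. Their sum
\[
L_P:=\omega_1+\cdots+\omega_{r-1}+H
\]
is ample. The relative tangent bundle of $\pi$ has a filtration with quotients $(\sF_m/\sF_{m-1})^*\otimes\sE/\sF_m$, which gives
\begin{equation}\label{KP_eq}
-K_P=2\sum_{m=1}^{r-1}\omega_m+\omega_{r-1}+(N-r+1)H.
\end{equation}

\begin{lemma}\label{alphaP_lemma}
We have $\alpha(P,L_P)\geq 1$.
\end{lemma}

\begin{proof}
We use the usual reduction to Borel-stable divisors. The variety $P$ is the locus $\{e\in\sE\}$ in the flag variety of type $(1,\dots,r-1,r+1)$ of $V^+$. It is thus a Schubert variety for a Borel subgroup $\mathsf{B}\subset GL(V^+)$ stabilizing $\C e$. Choose $\mathsf{B}$-stable divisors $D_m\in|\omega_m|$ for $m<r$ and $D_r\in|H|$, and put $\Delta:=\sum_{m=1}^rD_m$.

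Through a general point of $P$ there are $r$ lines, each obtained by moving just one of $\sF_1,\dots,\sF_{r-1},\sE$ in a pencil. In the last case $\sE$ moves among the subspaces containing $\sF_{r-1}+\C e$. These lines are dual to the basis $\omega_1,\dots,\omega_{r-1},H$. So every effective divisor has nonnegative integer coordinates in this basis. It follows that the $D_m$ are distinct prime divisors.

The preimage $\tilde P$ of $P$ in the complete flag variety is a Schubert variety, smooth over $P$. The pullback of $\Delta$ is a reduced divisor contained in the boundary $\partial\tilde P$ of the open cell. On a Bott-Samelson resolution $R\to\tilde P$, the boundary $\partial R$ has simple normal crossings and pushes forward to $\partial\tilde P$. Moreover, the class $K_R+\partial R$ is a pullback from $\tilde P$ \cite[Proposition 2.2.2]{BK05}. Hence $(\tilde P,\partial\tilde P)$ is log canonical, and so is $(P,\Delta)$.

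The unipotent radical of $\mathsf{B}$ has a dense orbit in $P$, so $k\Delta$ is the only $\mathsf{B}$-stable member of $|kL_P|$. By Borel's fixed point theorem it lies in the orbit closure of every member. The lemma follows from the lower semicontinuity of log canonical thresholds.
\end{proof}

Let $\Gm$ act on $V^+$ so that, in $(V^+)^*=V^*\oplus\C e^*$, the subspace $V^*$ has weight $0$ and $e^*$ has weight $-1$. This gives an action on $P$ and linearizations of $\sU$ and the $\sF_m$. The variety $P^\sharp$ is the flag bundle over $G\times\pr^1$ of the bundle $\sE$ with $\sE^*=\sU^*\oplus\sO_{\pr^1}(-1)$. Put
\[
Z_P:=\{\sF_1=\C e\}\subset P.
\]
This is a smooth irreducible subvariety of codimension $r$, fixed pointwise by $\Gm$.

\begin{lemma}\label{order_lemma}
A nonzero section of $kL_P$ of weight $j$ has order $k(r-1)+j$ along $Z_P$.
\end{lemma}

\begin{proof}
Along $Z_P$ each $\sF_m$ contains $e$, so each $\omega_m$ has a local generator of weight $-1$. The bundle $H$ has one of weight $0$. The ideal of $Z_P$ is locally generated by the ratios $\xi/e^*$ of sections of $\omega_1$, with $\xi\in V^*$, and these have weight $1$. So a function of weight $i$ has order $i$ along $Z_P$.
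\end{proof}

Put $x_i:=c_1((\sF_i/\sF_{i-1})^*)$. We regard $c_j(\sF_m^*)$ as the $j$-th elementary symmetric polynomial in $x_1,\dots,x_m$, and write $\nabla:=\sum_i\partial/\partial x_i$. The following estimate says that $e^*$ contributes little to average weights when $N$ is large.

\begin{proposition}\label{weight_proposition}
Let $f(x_1,\dots,x_{r-1})$ be a power series with nonnegative coefficients in the polynomials $c_j(\sF_m^*)$. Then
\[
\int_{P^\sharp}f\exp H\geq-\frac{1}{N+1}\int_P(rf+\nabla f)\exp H.
\]
\end{proposition}

\begin{proof}
We may assume that $f$ is a product of Chern classes. Introduce two more variables $x_r,x_{r+1}$. By the push-forward formula for flag bundles \cite[\S 4.1]{FP98}, $\pi_*f$ is the symmetric polynomial
\[
\phi_f:=\frac{\sum_{\sigma\in\mathfrak{S}_{r+1}}\operatorname{sgn}(\sigma)\,\sigma(x_rf)}{\prod_{i<j}(x_i-x_j)}
\]
evaluated at the Chern roots of $\sE^*$. This holds for any vector bundle $\sE$ of rank $r+1$. The operator $\nabla$ kills the denominator, and the antisymmetrization of $f$ is zero. Hence $\phi_{\nabla f}=\nabla\phi_f$.

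Apply the formula to the tautological bundle on a large Grassmannian. There $f$ is the class of an effective cycle, so $\phi_f$ is a nonnegative combination of Schur polynomials $s_\lambda$. Since $x_rf$ does not involve $x_{r+1}$, only partitions $\lambda$ with at most $r$ parts occur. It is thus enough to prove, for such $\lambda$, that
\begin{equation}\label{schur_eq}
-(N+1)\int_{G\times\pr^1}s_\lambda(\sE^*)\exp H\leq\int_G(rs_\lambda+\nabla s_\lambda)(\sE^*)\exp H.
\end{equation}

Put $J(\lambda):=\int_Gs_\lambda(\sU^*)\exp H$. Let $\varepsilon_i$ be the $i$-th unit vector, and let $\sum'$ denote a sum over those $i\leq r$ for which $\lambda-\varepsilon_i$ is a partition. By the branching rule, the left-hand side of \eqref{schur_eq} is
\[
(N+1){\sum}'J(\lambda-\varepsilon_i).
\]
By the bialternant formula for $s_\lambda$, the right-hand side is
\[
rJ(\lambda)+{\sum}'(\lambda_i+r+1-i)J(\lambda-\varepsilon_i).
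\]
With $\ell_i:=N-r-\lambda_i+i-1$, the inequality \eqref{schur_eq} therefore becomes
\begin{equation}\label{hook_eq}
{\sum}'(\ell_i+1)J(\lambda-\varepsilon_i)\leq rJ(\lambda).
\end{equation}

The degree formula for Schubert varieties \cite[Example 14.7.11]{Ful98} reads
\[
J(\lambda)=\frac{\delta(\ell)}{\ell_1!\cdots\ell_r!},\qquad\delta(\ell):=\prod_{i<j}(\ell_j-\ell_i),
\]
where $1/a!=0$ for $a<0$. Thus $(\ell_i+1)J(\lambda-\varepsilon_i)=\delta(\ell+\varepsilon_i)/(\ell_1!\cdots\ell_r!)$. The sequence $\ell$ is strictly increasing, so $\delta(\ell+\varepsilon_i)\geq 0$ for all $i$. Finally, $\sum_{i=1}^r\delta(\ell+\varepsilon_i)$ is an antisymmetric polynomial in $\ell$ whose part of top degree is $r\delta(\ell)$. It is therefore equal to $r\delta(\ell)$. This proves \eqref{hook_eq}.
\end{proof}

\section{A construction of K-unstable Fano manifolds}\label{proof_section}

We now construct the examples and prove Theorem \ref{mainthm}. Fix $d\geq 3$ and set
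\begin{gather*}
q:=\lceil\exp(2d(d+3))\rceil,\qquad r:=q^4,\qquad N:=r^2,\\
I:=\{q^3,q^3+1,\dots,r-1\},\qquad b_m:=(d+3)m-1.
\end{gather*}
These numbers satisfy
\begin{equation}\label{harmonic_eq}
\sum_{m\in I}\frac{1}{d(b_m+1)}\geq\frac{\log q}{d(d+3)}\geq 2.
\end{equation}
For $m\in I$ they also satisfy
\[
\binom{m+3}{3}-(m+1)b_m\geq\frac{m^3}{12}\geq\frac{q^9}{12}\geq N+1.
\]

Let $P$ be as in \S\ref{flag_section}. For each $m\in I$ choose a general linear map
\[
g_m\colon V^+\to H^0(\pr^{b_m},\sO(d)).
\]
It is injective, and Lemma \ref{ci_lemma} applies to its image. It defines a general section of the globally generated bundle $\sF_m^*\boxtimes\sO(d)$. Let
\[
Y\subset P\times\prod_{m\in I}\pr^{b_m}
\]
be the common zero scheme of these sections. In coordinates $z_m$ on $\pr^{b_m}$, it is given by $g_m(u)(z_m)=0$ for all $u\in\sF_m$ and $m\in I$.

By Bertini's theorem $Y$ is smooth, as is the variety defined in the same way by any subset of $I$. By Lemma \ref{ci_lemma}, $Y\to P$ is flat with irreducible fibers. So $Y$ is irreducible, and the preimage $Z\subset Y$ of $Z_P$ is irreducible of codimension $r$. Let $\zeta_m$ be the hyperplane class of $\pr^{b_m}$, and put
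\[
L:=L_P+\sum_{m\in I}\zeta_m.
\]

\begin{theorem}\label{Y_theorem}
The polarized manifold $(Y,L)$ has the following properties.
\begin{enumerate}
\item\label{Y1}
$\dim Y\leq 2r^3$, and both $\Gamma:=-K_Y-L$ and $NL-\Gamma$ are base point free.
\item\label{Y2}
$\alpha(Y,L)\geq d/(d+1)$.
\item\label{Y3}
$S(L;Z)\geq r+1/4$.
\end{enumerate}
\end{theorem}

\begin{proof}
\eqref{Y1} We have $\dim Y\leq rN+\sum_{m\in I}b_m\leq 2r^3$. By \eqref{KP_eq} and adjunction,
\[
\Gamma=\sum_{m<q^3}\omega_m+\omega_{r-1}+(N-r)H+\sum_{m\in I}(3m-1)\zeta_m.
\]
All the coefficients lie between $0$ and $N$.

\eqref{Y2} Apply Lemmas \ref{fib_lemma} and \ref{ci_lemma} to remove the factors $\pr^{b_m}$ one at a time. Together with \eqref{mono_eq} and Lemma \ref{alphaP_lemma}, this gives
\[
\alpha(Y,L)\geq\min\left\{1,\ \alpha\Bigl(P,L_P+\frac1d\sum_{m\in I}\omega_m\Bigr)\right\}\geq\frac{d}{d+1}.
\]

\eqref{Y3} The point is that the forms $h_m:=g_m(e)$ vanish on $Z$, because $e\in\sF_m$ there. We measure their contribution in three steps.

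\emph{Step 1: a degeneration.}
Let $Q_m:=\operatorname{Proj}\C[z_m,t_m]$, where $t_m$ is a new variable of degree $d$. On $Q_m$ we write $\zeta_m$ for $\frac1dc_1(\sO(d))$. Extend the action on $P$ to $Q:=P\times\prod_mQ_m$ by giving $z_m$ weight $0$ and $t_m$ weight $1$. For $u\in V^+$ write $u=\bar u+e^*(u)e$ with $\bar u\in V$. For $a\in\A^1$ define $Y_a\subset Q$ by
\[
h_m(z_m)=at_m,\qquad g_m(\bar u)(z_m)+e^*(u)t_m=0\qquad(u\in\sF_m,\ m\in I).
\]
Then $Y_1\simeq Y$. The second group of equations is an invariant section of $\bigoplus_m\sF_m^*\otimes\sO(d\zeta_m)$. Thus $\Gm$ preserves $Y_0$ and permutes the other $Y_a$ transitively.

The fiber of $Y_0$ over a point of $P$ is a product of subschemes of the $Q_m$. If $e\in\sF_m$, then the $m$-th factor is defined by $t_m$ and $g_m(\sF_m)$. If $e\notin\sF_m$, then its intersection with the ample divisor $\{t_m=0\}$ is defined by $g_m(\sF_m+\C e)$. In both cases Lemma \ref{ci_lemma} \eqref{ci1} shows that the factor has dimension $b_m-m$. So all the $Y_a$ have the expected codimension in the Cohen-Macaulay variety $Q$, and they form a flat family.

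\emph{Step 2: weights bound orders of vanishing.}
Let $k$ be large and divisible by $d$. Choose weight vectors in $H^0(Q,kL)$ that restrict to a basis of $H^0(Y_0,kL)$. By flatness they restrict to a basis on a general $Y_a$. Using the action, we see that they restrict to a basis on $Y_1=Y$.

A vector of weight $j$ is a sum of products $\sigma z^\mu t^\nu$, where $\sigma\in H^0(P,kL_P)$ has weight $j-|\nu|$. On $Y$ each $t_m=h_m$ vanishes along $Z$. By Lemma \ref{order_lemma}, the restriction of such a vector to $Y$ has order at least $k(r-1)+j$ along $Z$. Hence \eqref{weight_eq} gives
\begin{equation}\label{S_eq}
S(L;Z)\geq r-1+\frac{\Phi^\sharp}{\Phi},\qquad
\Phi:=\int_{Y_0}\exp L,\quad\Phi^\sharp:=\int_{Y_0^\sharp}\exp L.
\end{equation}

\emph{Step 3: the average weight.}
Let $C_m:=\{h_m=0\}\subset Q_m$. If $T$ records the degree and $y$ the weight, its coordinate ring has Hilbert series
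\[
\frac{1-T^d}{(1-T)^{b_m+1}(1-yT^d)}.
\]
Taking the value and the $y$-derivative at $y=1$, we find
\[
\int_{C_m}\zeta_m^{b_m}=1,\qquad\int_{C_m^\sharp}\zeta_m^{b_m+1}=\frac1d.
\]
By Step 1, the class of $Y_0$ in $P\times\prod_mC_m$ is
\[
\prod_{m\in I}\ \sum_{j=0}^mc_{m-j}(\sF_m^*)(d\zeta_m)^j,
\]
and the same expression gives the class of $Y_0^\sharp$ in $(P\times\prod_mC_m)^\sharp$.

For a multi-index $i=(i_m)_{m\in I}$ with $0\leq i_m\leq m$, put
\begin{gather*}
f_i:=\exp(\omega_1+\cdots+\omega_{r-1})\prod_{m\in I}c_{m-i_m}(\sF_m^*),\qquad
\kappa_i:=\prod_{m\in I}\frac{d^{i_m}}{(b_m-i_m)!},\\
p_i:=\int_Pf_i\exp H,\qquad p_i^\sharp:=\int_{P^\sharp}f_i\exp H.
\end{gather*}
We have $p_i\geq 0$ since the $\sF_m^*$ are globally generated. Moreover $\Phi=\sum_i\kappa_ip_i$. By \eqref{leibniz_eq} and \eqref{harmonic_eq},
\begin{equation}\label{Phi_eq}
\Phi^\sharp=\sum_i\kappa_i\left(p_i^\sharp+p_i\sum_{m\in I}\frac{1}{d(b_m-i_m+1)}\right)\geq\sum_i\kappa_ip_i^\sharp+2\Phi.
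\end{equation}

It remains to bound the $p_i^\sharp$. From $\nabla c_j(\sF_m^*)=(m-j+1)c_{j-1}(\sF_m^*)$ we get
\[
\nabla f_i=\binom r2f_i+\sum_{m\in I,\ i_m<m}(i_m+1)f_{i+\varepsilon_m}.
\]
For $i_m<m$ we also have $(i_m+1)\kappa_i\leq d(b_m-i_m)\kappa_i=\kappa_{i+\varepsilon_m}$. Proposition \ref{weight_proposition} now yields
\[
\sum_i\kappa_ip_i^\sharp\geq-\frac{r+\binom r2+|I|}{N+1}\,\Phi\geq-\frac34\Phi.
\]
Combining this with \eqref{S_eq} and \eqref{Phi_eq}, we obtain $S(L;Z)\geq r-1+2-3/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Since $d\geq 3$, we have $q\leq 2\exp(4d^2)$. Hence
\[
2r^4=2q^{16}\leq\exp(66d^2)\leq n.
\]
Put $M:=n+1-\dim Y$, so that $M\geq r^4$. By Theorem \ref{Y_theorem} \eqref{Y1}, Proposition \ref{fano_proposition} applies to $(Y,L)$ and produces a Fano manifold $X$ of dimension $n$. We have $N/M\leq r^{-2}$ and $N\dim Y/M^2\leq 2r^{-3}$. Theorem \ref{Y_theorem} \eqref{Y2} gives
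\[
\alpha(X)\geq\frac{d}{d+1}\cdot\frac{1}{1+r^{-2}}>1-\frac1d,
\]
and Theorem \ref{Y_theorem} \eqref{Y3} gives
\[
S(-K_X;Z_X)\geq\frac{r+1/4}{1+2r^{-3}}>r=\codim Z_X.
\]
By Theorem \ref{val_theorem}, $X$ is not K-semistable.
\end{proof}

\end{document}
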